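\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ug}{\underline{\mathfrak{g}}}
\newcommand{\hg}{\hat{\mathfrak{g}}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\un}{\underline{\mathfrak{n}}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Walg}{\mathcal{W}}
\newcommand{\uW}{\underline{\mathcal{W}}}
\newcommand{\Orb}{\mathbb{O}}
\newcommand{\OCat}{\mathcal{O}}
\newcommand{\Ca}{\mathsf{C}}
\newcommand{\HC}{\mathsf{B}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Ann}{\operatorname{Ann}}
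\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\wt}{\operatorname{wt}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}
\title{Characters of irreducible modules over finite and affine W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $e$ be any nilpotent element of a simple Lie algebra. We prove a Kazhdan--Lusztig type character formula for every irreducible highest weight module over the finite W-algebra of $e$, with no condition on the central character. We do the same for the affine W-algebra of $e$, in the Ramond sector and at any non-critical level. The link with Lie algebras is the rank of a Shapovalov matrix over a primitive quotient of the enveloping algebra of a Levi subalgebra.
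\end{abstract}
\maketitle
\markright{CHARACTERS OF MODULES OVER W-ALGEBRAS}

\section{Introduction}
In this paper we compute the characters of the irreducible highest weight modules over W-algebras, both finite and affine.

Let $\g$ be a simple Lie algebra over $\C$ and $(e,h,f)$ an $\mathfrak{sl}_2$-triple in $\g$. These data determine the finite W-algebra $\Walg$, see \cite{Premet}. For each level $k\in\C$ they also determine a vertex algebra $\Walg^k$, the affine W-algebra, see \cite{KRW}. The finite dimensional irreducible $\Walg$-modules correspond, up to the action of a finite group, to the primitive ideals attached to the orbit of $e$, see \cite{HC}. Their dimensions are closely related to the Goldie ranks of these ideals. For this reason Losev and Panin \cite{LP} point to the need for Kazhdan--Lusztig type formulas for these modules at an arbitrary central character. Bezrukavnikov and Losev \cite{BL2} ask for such formulas involving only finite Kazhdan--Lusztig polynomials.

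Both $\Walg$ and $\Walg^k$ have a highest weight theory. Let $\z$ be a Cartan subalgebra of $\z_\g(e,h,f)$, and set $\ug:=\z_\g(\z)$. This is a minimal Levi subalgebra containing $e$. The role of a highest weight is played by a finite dimensional irreducible module $V$ over the finite W-algebra $\uW$ of $(\ug,e)$, see \cite{BGK} and Section \ref{SS_hw}. We write $L_{\Walg}(V)$ and $L^k(V)$ for the corresponding irreducible modules over $\Walg$ and $\Walg^k$. Every finite dimensional irreducible $\Walg$-module is of the form $L_\Walg(V)$. Modules over $\Walg^k$ are always Ramond twisted in this paper; for even $e$ there is no twist.

\subsection{Known results}
The characters of the modules $L_\Walg(V)$ were found in type A by Brundan and Kleshchev \cite{BK}. Losev found them when $e$ is principal in $\ug$, see \cite{LOCat}, and for all $e$ when the central character is integral, see \cite{W_dim}. For rational central characters, \cite{BL2} gives access to the dimensions of equivariantly irreducible modules through characteristic $p$ and affine Kazhdan--Lusztig polynomials.

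In the affine case the expected answers go back to Frenkel, Kac, Roan and Wakimoto \cite{FKW,KRW,KW2}. Arakawa found the irreducible characters for minimal and for principal $e$, see \cite{A0,A1}. In \cite{A2} he studied the reduction of a parabolic category $\OCat$ when $e$ has a good even grading. In type A this gives the characters of all irreducible modules with finite dimensional top component. Further cases are treated in \cite{AE,DR}. We understand that Dhillon and F{\ae}rgeman have announced work on reduction functors for general $e$. We have not seen it, and it may overlap with Section \ref{S_red}.

When $e$ is not principal in $\ug$, the methods of \cite{W_dim,A2} start from a parabolic category $\OCat$ attached to a grading of $\g$. This imposes integrality conditions, and in general it misses some of the highest weights $V$, see Example \ref{Ex:G2}.

\subsection{Main result}\label{SS_main}
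Set $\lf:=[\ug,\ug]$, and let $\tf$ be a Cartan subalgebra of $\lf$ containing $h$. Put
$$m:=\tfrac12(\dim\z_\lf(e)-\dim\tf).$$
Fix an integral element $\theta\in\z$ with $\z_\g(\theta)=\ug$. Choose a Borel subalgebra of $\g$ containing $\tf\oplus\z$ and the positive eigenspaces of $\operatorname{ad}\theta$. Let $\hg$ be the affine Lie algebra of $\g$. We write $\Delta(\lambda)$ and $L(\lambda)$ for the Verma module and the irreducible module with highest weight $\lambda-\rho$, over whichever Lie algebra is being discussed.

Let $\Gamma$ be the lattice of pairs $(\alpha,n)$, where $\alpha\in\z^*$ is the restriction of an element of the root lattice and $n\in\Z$. It grades $\hg$, with $n$ recording the power of $t$. Fix an integer $c$ larger than all eigenvalues of $\operatorname{ad}\theta$, and set $\deg(\alpha,n):=\langle\alpha,\theta\rangle+cn$. Then $\hg=\hg_-\oplus\ug\oplus\hg_+$ modulo the center, according to the sign of the degree. Let $\g^e:=\z_\g(e)$ and $\hg^e_\pm:=\hg_\pm\cap\g^e[t^{\pm1}]$. Set
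$$R:=\prod_{\gamma\text{ in }\hg_-}(1-e^\gamma),\qquad R_e:=\prod_{\gamma\text{ in }\hg^e_-}(1-e^\gamma),$$
where $\gamma$ runs over the $\Gamma$-weights with multiplicities. Characters of highest weight modules are taken with respect to $\Gamma$, with the highest weight placed at $0$.

Let $\J\subset U(\ug)$ be the primitive ideal corresponding to $V$. By Duflo's theorem there is an irreducible $\hg$-module $L(\lambda)$ of level $k$ such that the $\ug$-module generated by its highest vector has annihilator $\J$. Write
$$\ch L(\lambda)=\sum_\nu a_\nu\ch\Delta(\nu),$$
and let $\gamma(\nu)\in\Gamma$ be the image of $\nu-\lambda$. If $k$ is not critical, the integers $a_\nu$ are given by the Kazhdan--Lusztig polynomials of the integral Weyl group of $\lambda$, see \cite{KT}.

\begin{Thm}\label{Thm:main}
For all $e$, $k$ and $V$ we have
\begin{equation}\label{eq:main}
\ch L^k(V)=\frac{\dim V}{R_e}\cdot
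\frac{\sum_\nu a_\nu\langle\nu,\xi\rangle^m e^{\gamma(\nu)}}{\sum_{\gamma(\nu)=0}a_\nu\langle\nu,\xi\rangle^m}.
\end{equation}
Here the denominator is a nonzero polynomial in $\xi\in\tf$, and the ratio does not depend on $\xi$.
\end{Thm}

The theorem is also true at the critical level, where we make no claim about the values of the $a_\nu$. The top component of $L^k(V)$ is $L_\Walg(V)$. So the terms with $n=0$ give the following.

\begin{Cor}\label{Cor:finite}
The character of $L_\Walg(V)$ is given by (\ref{eq:main}), where now $L(\lambda)$ is a $\g$-module and $R_e$ is the product over the weights of $\g^e$ that are negative on $\theta$. In particular, only finite Kazhdan--Lusztig polynomials occur.
\end{Cor}

It remains to find $\dim V$. In the next statement $\lf$ can be any semisimple Lie algebra, with Weyl group $W$, and $e\in\lf$ can be any nilpotent element. Let $V$ be a finite dimensional irreducible module over the W-algebra of $(\lf,e)$. Let $n_V$ be the size of its orbit under the component group of the centralizer of $e$. This orbit was computed in \cite{LO} and \cite[Theorem 5.2, Corollary 5.3]{BL}. The primitive ideal of $V$ has the form $\Ann L(d\mu)$. Here $\mu$ is dominant, and $d$ is a Duflo involution in the integral Weyl group such that $L(d\mu)$ is obtained by translation from $L(d\mu')$, with $\mu'$ regular dominant. Write $\ch L(d\mu)=\sum_\nu b_\nu\ch\Delta(\nu)$. Let $W_h$ be the stabilizer of $h$ in $W$, and set
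$$P_e(\xi):=\sum_{w\in W/W_h}\ \prod_{\alpha:\ \langle\alpha,h\rangle\in\{0,1\}}\langle w\alpha,\xi\rangle,$$
where $\alpha$ runs over the roots of $\lf$.

\begin{Prop}\label{Prop:dim}
The polynomial $P_e$ is nonzero, and
$$n_V(\dim V)^2P_e(\xi)=\frac1{(2m)!}\sum_{w\in W}\sum_\nu b_\nu\langle\nu-\mu,w\xi\rangle^{2m}.$$
\end{Prop}

This proposition combines \cite{HC} with a classical way of reading multiplicities from characters, compare \cite{BV,Joseph,BBM}. We include it to make (\ref{eq:main}) explicit.

\subsection{Ideas of proof and structure of the paper}
Any $\ug$-module $N$ has a Shapovalov map $\Ind N\to\Coind N$ between the induced and the coinduced $\hg$-modules. In each weight this map is given by a matrix over $U(\ug)$ that does not depend on $N$. We evaluate this matrix on two very different modules with annihilator $\J$. One is a highest weight module, and then the image is $L(\lambda)$. The other is the Whittaker module attached to $V$.

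The first step is to show that the two evaluations have the same rank, once ranks are suitably normalized. That an induced module is largely controlled by the annihilator of the inducing module is a principle known from \cite{MiS,KM,MS}. We need a numerical form of it.

The second step is to show that quantum Hamiltonian reduction turns the image in the Whittaker case into $L^k(V)$. Here we follow the scheme of Arakawa \cite{A1,A2}: compute the reduction of the induced and the coinduced modules, then deduce exactness. Working with Whittaker modules over $\ug$ removes the integrality conditions, as in \cite{LOCat}. It also removes the need for an even grading, because $e$ is even in $\ug$.

Section \ref{S_rank} contains the first step and the proof of Proposition \ref{Prop:dim}. Section \ref{S_red} contains the second step and the proof of Theorem \ref{Thm:main}. Section \ref{S_ex} gives an example.

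\section{Ranks of invariant matrices}\label{S_rank}
\subsection{Main result on ranks}
In this section $\lf$ is a semisimple Lie algebra, $L$ is the corresponding simply connected group, $\U:=U(\lf)$, and $\Lambda$ is the weight lattice. We write $\Orb$ for the orbit of $e\in\lf$, $\uW$ for the W-algebra of $(\lf,e)$, and $\lf(j)$ for the $j$-eigenspace of $\operatorname{ad}h$. Let $\chi$ be the pairing with $e$ under an invariant form. The codimension of $\Orb$ in the nilpotent cone $\mathcal N$ is $2m$.

Suppose that $e$ is even, and set $\un:=\bigoplus_{j<0}\lf(j)$. A $\U$-module $N$ is called {\it Whittaker} if the elements $x-\chi(x)$, $x\in\un$, act locally nilpotently. We write $\Wh N$ for their common kernel. Let $\mathcal Q$ be the quotient of $\U$ by the left ideal that they generate. Then $\uW=\Wh\mathcal Q$, and we set $\Sk V:=\mathcal Q\otimes_{\uW}V$.

For $X$ in the category $\OCat$ with $\ch X=\sum c_\nu\ch\Delta(\nu)$, set
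$$f_X(\xi):=\sum_\nu c_\nu e^{\langle\nu,\xi\rangle},\qquad\xi\in\tf.$$
Let $f_X^{(j)}$ be the homogeneous component of degree $j$ in its Taylor series.

Let $E,E'$ be finite dimensional $L$-modules, and let $\varphi\in(\Hom(E,E')\otimes\U)^L$. For every $\U$-module $N$ we get an $\lf$-linear map $\varphi_N:E\otimes N\to E'\otimes N$.

\begin{Thm}\label{Thm:rank}
Let $e$ be even. Let $V$ be a finite dimensional irreducible $\uW$-module, and let $X\in\OCat$ be irreducible with $\Ann X=\Ann\Sk V$. Set
$$Y:=\im\varphi_X,\qquad r:=\frac{\dim\Wh(\im\varphi_{\Sk V})}{\dim V}.$$
Then $f_Y^{(j)}=0$ for $j<m$, and $f_Y^{(m)}=rf_X^{(m)}$.
\end{Thm}

\subsection{Whittaker modules and Harish-Chandra bimodules}
For a Harish-Chandra bimodule $M$ with associated variety in $\overline\Orb$, we write $\mult M$ for the multiplicity of $\gr M$ along $\Orb$. Let $A$ be the component group of $Z_L(e,h,f)$. We use the following known facts. In (W1) and (W2), $e$ is even.

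\begin{itemize}
\item[(W1)] The functors $\Wh$ and $\Sk$ are mutually inverse equivalences between Whittaker modules and $\uW$-modules. If $N$ is Whittaker, then $H^i(\un,N\otimes\C_{-\chi})=0$ for $i>0$. See Skryabin's appendix to \cite{Premet}, and \cite{GG}. It follows that $\dim\Wh(E\otimes N)=\dim E\cdot\dim\Wh N$ for finite dimensional $E$.
\item[(W2)] The functor $M\mapsto M\otimes_\U\mathcal Q$ is exact on Harish-Chandra bimodules and takes values in Whittaker modules. Set $M_\dagger:=\Wh(M\otimes_\U\mathcal Q)$. If $M$ has associated variety in $\overline\Orb$, then $\dim M_\dagger=\mult M$. See \cite{Ginzburg} and \cite[Section 3.5]{HC}.
\item[(W3)] Let $V$ be a finite dimensional irreducible $\uW$-module. Its primitive ideal $\J$ has associated variety $\overline\Orb$, and equals $\Ann\Sk V$ when $e$ is even. If $\J M=0$, then the left $\uW$-module $M_\dagger$ is a direct sum of modules from the $A$-orbit of $V$. For any $e$ we have $\mult(\U/\J)=n_V(\dim V)^2$. See \cite{HC}.
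\item[(O1)] Let $X\in\OCat$ be irreducible, and let $\Ann X$ have associated variety $\overline\Orb$. Then the lowest nonzero component of $f_X$ has degree $m$. See \cite{Joseph} and \cite[Chapters 9, 10]{Jantzen}.
\item[(O2)] Let $\mu$ be dominant. For $X\in\OCat$ with weights in $\mu+\Lambda$, let $\HC_\mu(X)$ be the bimodule of $\lf$-finite linear maps $\Delta(\mu)\to X$. This is an exact functor to Harish-Chandra bimodules, and it commutes with $E\otimes\bullet$. We have $\HC_\mu(\Delta(\mu))=\U/\Ann\Delta(\mu)$. The multiplicity of an irreducible $L$-module $E$ in $\HC_\mu(\Delta(\nu))$ is $\dim E_{\nu-\mu}$. See \cite{BG} and \cite[Chapter 6]{Jantzen}.
\end{itemize}

\subsection{A formula for multiplicities}
Here $e$ is arbitrary. Call $X\in\OCat$ {\it small} if the associated variety of $\Ann X$ lies in $\overline\Orb$.

\begin{Lem}\label{Lem:mult}
Let $\mu$ be dominant, and let $X$ be small with weights in $\mu+\Lambda$. Then
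$$\sum_{w\in W}f_X(w\xi)e^{-\langle\mu,w\xi\rangle}=\mult\HC_\mu(X)\cdot P_e(\xi)+(\text{terms of degree}>2m).$$
\end{Lem}
\begin{proof}
Set $M:=\HC_\mu(X)$, and choose an $L$-stable good filtration on $M$. Let $T$ be the maximal torus with Lie algebra $\tf$. By (O2), the $L$-character of $M$ is $\Ind_T^L(f_Xe^{-\mu})$.

Write the graded $L$-character of $\gr M$ as $K(q)[S(\lf)]$, where $K$ is a Laurent polynomial in $q$ with coefficients in the representation ring of $L$. Let $d_1,\dots,d_\ell$ be the degrees of the basic invariants. Kostant's theorem gives
$$K(q)\,[\C[\mathcal N]]=[\gr M]\prod_i(1-q^{d_i}).$$
Each irreducible $L$-module occurs in $\gr M$ and in $\C[\mathcal N]$ finitely many times, so we may expand both sides at $q=1$. There $[\C[\mathcal N]]$ becomes $\Ind_T^L1$, and $\Ind_T^L$ is injective on $W$-invariant characters. Hence $\Theta:=K/\prod_i(1-q^{d_i})$ is regular at $q=1$, and $\Ind_T^L\Theta(1)=[M]$. It follows that $|W|\Theta(1)$ is the left hand side of the formula in the lemma.

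Now put $q=e^{-\hbar}$ and expand $K$ in $(\xi,\hbar)$. The expansion starts in degree $\operatorname{codim}_\lf\Orb=\ell+2m$, with $\mult M$ times the $T\times\C^\times$-equivariant class of $\overline\Orb$, see \cite{BBM}. Let $P\subset L$ be the parabolic subgroup with Lie algebra $\bigoplus_{j\geqslant0}\lf(j)$. The variety $\overline\Orb$ is resolved by $L\times^P\bigoplus_{j\geqslant2}\lf(j)$. By localization, its class is
$$\hbar^\ell\sum_{w\in W/W_h}w\left(\frac{\prod_{\langle\alpha,h\rangle\leqslant1}(\alpha+\hbar)}{\prod_{\langle\alpha,h\rangle<0}\alpha}\right).$$
The product $\prod_i(1-q^{d_i})$ starts with $|W|\hbar^\ell$. Dividing by it and setting $\hbar=0$ proves the lemma.
\end{proof}

\begin{Lem}\label{Lem:vanish}
Let $Y$ be a rational linear combination of classes of small modules with weights in a fixed coset of $\Lambda$. Then $f_Y^{(j)}=0$ for $j<m$. If $\mult\HC_\mu(Y)\cdot P_e=0$ for all dominant $\mu$ in this coset, then also $f_Y^{(m)}=0$.
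\end{Lem}
\begin{proof}
Take $j<m$ for the first claim and $j=m$ for the second. By Lemma \ref{Lem:mult}, the component of degree $2j$ of $\sum_wf_Y(w\xi)e^{-\langle\mu,w\xi\rangle}$ vanishes for all dominant $\mu$ in the coset. This component is a polynomial in $\mu$, and these $\mu$ are Zariski dense. So its part of degree $j$ in $\mu$ vanishes identically:
$$\sum_wf_Y^{(j)}(w\xi)\langle\mu,w\xi\rangle^j=0\qquad\text{for all }\mu\in\tf^*.$$
The powers $\mu^j$ span $S^j(\tf^*)$. Hence we may replace $\mu^j$ by the polynomial complex conjugate to $f_Y^{(j)}$. For real $\xi$ we get $\sum_w|f_Y^{(j)}(w\xi)|^2=0$, and so $f_Y^{(j)}=0$.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem \ref{Thm:rank}]
The group $Z_L(e,h,f)$ preserves $\un$, $\chi$ and $\varphi$. So $r$ does not change when $V$ is replaced by another module from its $A$-orbit.

Let $M$ be a Harish-Chandra bimodule annihilated on the left by $\J:=\Ann X$. Then $\varphi_M$ is a map of bimodules. By (W2) we have
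$$(\im\varphi_M)\otimes_\U\mathcal Q=\im\varphi_{M\otimes_\U\mathcal Q}.$$
By (W1) and (W3), the module $M\otimes_\U\mathcal Q$ is a direct sum of $\mult M/\dim V$ modules $\Sk V'$, with $V'$ in the orbit of $V$. Therefore
\begin{equation}\label{eq:rank}
\mult(\im\varphi_M)=r\mult M.
\end{equation}
Apply this to $M=\HC_\mu(X)$. By (O2) we have $\im\varphi_M=\HC_\mu(Y)$. So $\mult\HC_\mu([Y]-r[X])=0$ for all dominant $\mu$ in the coset of the weights of $X$. Both $X$ and $Y\subset E'\otimes X$ are small, and the theorem follows from Lemma \ref{Lem:vanish}.
\end{proof}

Taking $M=\U/\J$ in (\ref{eq:rank}) explains what $r$ is. It is the length of the image of $\varphi$ over the fraction ring of $\U/\J$, divided by the Goldie rank of $\J$. We will not use this.

\begin{proof}[Proof of Proposition \ref{Prop:dim}]
If $P_e$ were zero, then Lemma \ref{Lem:vanish} applied to $L(d\mu)$ would contradict (O1).

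Set $\J:=\Ann L(d\mu)$, $\J':=\Ann L(d\mu')$ and $X':=\Delta(\mu')/\J'\Delta(\mu')$. The defining property of the Duflo involution is that $L(d\mu')$ is the socle of $X'$. The quotient has smaller Gelfand--Kirillov dimension, and $\Ann X'=\J'$, see \cite[Chapters 7, 10]{Jantzen}.

Let $X$ be the translation of $X'$ to $\mu$. It is a quotient of $\Delta(\mu)$ containing $L(d\mu)$, and $X/L(d\mu)$ has smaller Gelfand--Kirillov dimension. The annihilator of a translated module depends only on the annihilator of the original one, see \cite[Chapter 5]{Jantzen}. So $\Ann X=\J$, and (O2) gives $\HC_\mu(X)=\U/\J$. Hence
$$\mult\HC_\mu(L(d\mu))=\mult(\U/\J)=n_V(\dim V)^2$$
by (W3). Now take the component of degree $2m$ in Lemma \ref{Lem:mult}.
\end{proof}

\section{Reduction of Whittaker modules}\label{S_red}
We return to the notation of Section \ref{SS_main}. The element $e$ is distinguished in $\ug$, hence even. So the notions of Section \ref{S_rank} apply to $\ug$-modules.

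\subsection{The BRST complex}\label{SS_BRST}
We recall the construction of $\Walg^k$ from \cite{KRW,KW1}. Let $(\cdot|\cdot)$ be the normalized invariant form, $\chi:=(e|\cdot)$ and $\n:=\bigoplus_{j<0}\g(j)$. Choose a basis $u_\alpha$ of $\n$ consisting of weight vectors for $h$ and $\z$, with structure constants $c_{\alpha\beta}^\gamma$.

Let $C$ be the tensor product of the universal affine vertex algebra of level $k$ with two free field algebras. The first has odd generators $\phi_a$, $a\in\n$, and $\phi^\alpha\in\n^*$, paired in the natural way. The second has even generators $\Phi_a$, $a\in\g(-1)$, with $[{\Phi_a}_\lambda\Phi_b]=-\chi([a,b])$. We put $\Phi_a:=0$ for $a\in\g(j)$, $j<-1$. In place of the currents $a\in\g$ we use the generators $y_a:=a-\chi(a)$.

For $a\in\g(j)$, the generators $y_a,\phi_a,\Phi_a$ have conformal weight $\wt=1+j/2$. For $u_\alpha\in\g(j)$ we have $\wt\phi^\alpha=-j/2$. The field
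$$D=\sum_\alpha(y_{u_\alpha}+\Phi_{u_\alpha})\phi^\alpha-\frac12\sum c_{\alpha\beta}^\gamma\phi_{u_\gamma}\phi^\alpha\phi^\beta$$
has conformal weight $1$. The operator $\dd:=D_{(0)}$ is a differential on $C$, and $\Walg^k=H^0(C,\dd)$.

We need the following form of \cite[Theorem 4.1]{KW1}. Call an element of $C$ {\it decomposable} if it is a linear combination of normally ordered products of generators and their derivatives, each having at least two factors or at least one derivative. For each $u$ in a homogeneous basis of $\g^e$ there is a cocycle $w^u$ of conformal weight $\wt y_u$ such that $w^u-y_u$ is decomposable. These cocycles freely generate $\Walg^k$. We can choose them homogeneous for $\z$.

Let $\mathfrak X\cong\n\oplus\g\oplus\g(-1)\oplus\n^*$ be the span of the generators. For $x\in\mathfrak X$, the element $\dd x-\dd_1x$ is decomposable, where
$$\dd_1\phi_a=y_a+\Phi_a,\qquad\dd_1y_a=\sum_\alpha\chi([u_\alpha,a])\phi^\alpha,$$
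$$\dd_1\Phi_a=-\sum_\alpha\chi([u_\alpha,a])\phi^\alpha,\qquad\dd_1\phi^\alpha=0.$$
The map $\operatorname{ad}e:\bigoplus_{j\geqslant-1}\g(j)\to\bigoplus_{j\geqslant1}\g(j)$ is surjective with kernel $\g^e$. Hence
\begin{equation}\label{eq:qis}
\g^e\to(\mathfrak X,\dd_1),\ u\mapsto y_u,\quad\text{is a quasi-isomorphism.}
\end{equation}

In a Ramond twisted module, the field of a homogeneous element $x$ is $\sum_{n\in\Z}x_nz^{-n-\wt x}$. The modes $x_n$, $x\in\mathfrak X$, span a Lie superalgebra $\af$ together with $1$. Its smooth modules are the Ramond twisted $C$-modules, see \cite{Li,DK}. The operators $a_n+\frac k2(h|a)\delta_{n,0}$, $a\in\g$, satisfy the standard relations of $\hg$ at level $k$. The operator $D_0$ squares to zero, and $[D_0,x_n]=(\dd x)_n$ for all $x\in C$. So the cohomology of $D_0$ is a Ramond twisted $\Walg^k$-module.

The superalgebra $\af$ is graded by $\Gamma$, and we write $\af=\af_-\oplus\af_0\oplus\af_+$ according to the sign of the degree. Since $\ug\cap\g(-1)=0$, no mode of $\Phi$ has degree $0$. So $\af_0$ generates the algebra
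$$Z=U(\ug)\otimes\operatorname{Cl}(\un\oplus\un^*).$$
For a $Z$-module $T$, let $\Ind T=U(\af_-)\otimes T$ and $\Coind T=\Hom(U(\af_+),T)$ be the induced and the graded coinduced $\af$-modules. For a $\ug$-module $N$, we define the $\hg$-modules $\Ind N$ and $\Coind N$ of level $k$ in the same way.

Let $F$ be the Fock module for the free fields that is induced from $\Lambda(\un^*)$. The free field modes of positive and negative degree are paired nondegenerately, so $F$ is also coinduced from $\Lambda(\un^*)$. For a $\Gamma$-graded $\hg$-module $M$ of level $k$ with degrees bounded above, set
$$H^i(M):=H^i(M\otimes F,D_0).$$
With $T:=N\otimes\Lambda(\un^*)$ we have
$$(\Ind N)\otimes F=\Ind T,\qquad(\Coind N)\otimes F=\Coind T.$$
In each summand of $D$ the factors supercommute. So a monomial in $D_0$ that contains a mode of positive degree annihilates $T$. It follows that $D_0$ acts on $T$ as the differential of the standard complex for $H^*(\un,N\otimes\C_{-\chi})$. If $N$ is Whittaker, then $H^*(T)=\Wh N$ by (W1).

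\subsection{A filtration}
Define the {\it size} of a mode of a homogeneous generator $x\in\mathfrak X$ to be $s(x):=\wt x-\frac14$. Sizes may be negative. The size of a monomial in such modes is the sum of the sizes of its factors. Its {\it weight} is the sum of their conformal weights.

The bracket of modes of $x$ and $x'$ is the sum of a mode of weight $\wt x+\wt x'-1$ and a scalar. The scalar can be nonzero only if $\wt x+\wt x'\geqslant1$. So brackets lower both the size and the weight. The size therefore defines a filtration $F_\bullet$, indexed by $\frac14\Z$, on the algebra $\mathbf U$ generated by $\af$. The associated graded algebra is free supercommutative on the modes.

\begin{Lem}\label{Lem:leading}
On any Ramond twisted $C$-module, $[D_0,x_n]-(\dd_1x)_n$ is a locally finite sum of monomials of size less than $s(x)$. Likewise, $w^u_n-(y_u)_n$ is a locally finite sum of monomials of size less than $s(y_u)$ and of weight at most $\wt y_u$.
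\end{Lem}
\begin{proof}
Consider a normally ordered product of conformal weight $\delta$ that has at least two factors or a derivative. The conformal weights of the underlying generators add up to at most $\delta$. Their sizes add up to at most $\delta-\frac12$.

It remains to see that the modes of a normally ordered product obey the bounds given by its factors. A derivative multiplies modes by scalars. Let $a$ be a derivative of a generator. By the twisted Borcherds identity, $({:}ab{:})_n$ is the normally ordered sum of the products $a_jb_{n-j}$, plus a finite combination of the modes $(a_{(i)}b)_n$ with $i\geqslant0$. The elements $a_{(i)}b$ are combinations of products with fewer factors than ${:}ab{:}$, and with no larger size or weight. We conclude by induction on the number of factors.
\end{proof}

\subsection{Highest weights}\label{SS_hw}
The Zhu algebra of $\Walg^k$ for Ramond twisted modules is $\Walg$, and the images of the $w^u$ are PBW generators of $\Walg$, see \cite{DK}. Grade $\Walg$ by $\theta$, and set
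$$\Ca:=\Walg_{\geqslant0}/(\Walg_{\geqslant0}\cap\Walg\Walg_{>0}).$$
This algebra is spanned by the ordered monomials in the $w^u$ with $u\in\ug^e$.

Suppose a $\Walg^k$-module is graded by the monoid generated by the weights of $\hg_-$. Then $\Ca$ acts on its component of weight $0$. By Zhu's theory and \cite{BGK}, each finite dimensional irreducible $\Ca$-module occurs in this way for exactly one irreducible module. These are the irreducible highest weight modules. The component with $n=0$ of such a module is the irreducible $\Walg$-module with the same highest weight.

In particular, $\Ca$ acts on the weight $0$ component $\Wh N$ of $H^0(\Ind N)$, naturally in the Whittaker module $N$. Taking $N=\mathcal Q$, we see that this action comes from a homomorphism $\iota:\Ca\to\uW$. An isomorphism between these two algebras was first constructed in \cite{BGK}. We use $\iota$ to label highest weights, as the next lemma permits.

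\begin{Lem}\label{Lem:iota}
The map $\iota$ is an isomorphism.
\end{Lem}
\begin{proof}
Let $u\in\ug^e$. We compute $\iota(w^u)\in\uW\subset\mathcal Q$ by applying $w^u_0$ to $1\otimes1\in\mathcal Q\otimes\Lambda(\un^*)$. Use Lemma \ref{Lem:leading}, and move to the right all factors that annihilate this vector. We obtain $u$ plus a combination of monomials in $\bigoplus_{j\geqslant0}\ug(j)$. Each of these monomials has weight at most $\wt y_u$ and size less than $s(y_u)$. So it has smaller weight or at least two factors.

The weight defines the Kazhdan filtration, and $\gr\uW$ is the algebra of functions on the Slodowy slice, see \cite{GG}. On this slice the symbols of the $\iota(w^u)$ are the linear coordinates $u$ plus nonlinear terms. They therefore generate $\gr\uW$ freely. So $\iota$ sends a spanning set of $\Ca$ to a basis of $\uW$.
\end{proof}

\subsection{Induced and coinduced modules}
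\begin{Prop}\label{Prop:Verma}
Let $N$ be a Whittaker $\ug$-module with $\dim\Wh N<\infty$.
\begin{enumerate}
\item We have $H^i(\Ind N)=H^i(\Coind N)=0$ for $i\neq0$.
\item The $\Walg^k$-module $H^0(\Ind N)$ is generated by $\Wh N$, and its character is $\dim\Wh N/R_e$.
\item Every nonzero graded submodule of $H^0(\Coind N)$ meets $\Wh N$.
\end{enumerate}
\end{Prop}
\begin{proof}
The proof is in several steps.

{\it Step 1}. The subspace $T_0:=\Wh N\otimes\Lambda(\un^*)$ is a finite dimensional subcomplex of $T=N\otimes\Lambda(\un^*)$, and it generates $T$ over $Z$. Set $F_jT:=(F_jZ)T_0$. The operator $D_0$ preserves this filtration, because commuting with $D_0$ does not raise the size in $Z$.

The filtration is bounded below. Indeed, the elements $y_a$, $a\in\un$, annihilate $T_0$, and can be moved to the right in any monomial. The remaining elements $y_a$ have positive size, and the Clifford algebra is finite dimensional.

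{\it Step 2}. Give $\Ind T=U(\af_-)\otimes T$ the tensor product filtration. By the PBW theorem it is compatible with the filtration on $\mathbf U$. It is exhaustive and bounded below in each degree, because the graded components of $U(\af_-)$ are finite dimensional. We have $\gr\Ind T=S(\af_-)\otimes\gr T$.

For $x\in U(\af_-)$ and $v\in T$ we have $D_0xv=[D_0,x]v\pm xD_0v$. By Lemma \ref{Lem:leading}, the operator $D_0$ preserves the filtration, and $\gr\Ind T$ is the tensor product of the complexes $(S(\af_-),\dd_1)$ and $\gr T$.

Identify $S(\hg^e_-)$ with the span of the ordered monomials in the modes $w^u_n$ of negative degree. These modes commute with $D_0$, so applying them gives a filtered map of complexes
$$S(\hg^e_-)\otimes T\to\Ind T.$$
By Lemma \ref{Lem:leading}, the associated graded map is induced by the inclusion $\hg^e_-\to(\af_-,\dd_1)$. This inclusion is a quasi-isomorphism by (\ref{eq:qis}). By the K\"unneth formula, so is the associated graded map, and hence so is the map itself. Thus
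$$H^*(\Ind N)=S(\hg^e_-)\otimes\Wh N.$$
This proves (2) and half of (1).

{\it Step 3}. Let $\pi:\Coind T\to T$ be the projection to degree $0$. It commutes with $D_0$ and $Z$, and it vanishes on $\af_-\Coind T$. An element $v\in\Coind T$ is identified with the map $x\mapsto\pi(xv)$ on $U(\af_+)$. Set
$$F_j\Coind T:=\{v\mid\pi((F_i\mathbf U)v)\subset F_{i+j}T\text{ for all }i\}.$$
This filtration is compatible with that on $\mathbf U$. By the PBW theorem, the condition may be checked on $F_iU(\af_+)$ alone. So the filtration is exhaustive and bounded below in each degree, and $\gr\Coind T=\Hom(S(\af_+),\gr T)$.

We have $\pm\pi(xD_0v)=D_0\pi(xv)-\pi([D_0,x]v)$. By Lemma \ref{Lem:leading}, the operator $D_0$ preserves the filtration, and $\gr\Coind T$ is the Hom complex from $(S(\af_+),\dd_1)$ to $\gr T$.

Now use the ordered monomials $w$ in the modes $w^u_n$ of positive degree to define a filtered map of complexes
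$$\Coind T\to\Hom(S(\hg^e_+),T),\qquad v\mapsto(w\mapsto\pi(wv)).$$
Its associated graded map is the restriction along $S(\hg^e_+)\to S(\af_+)$. As in Step 2, it is a quasi-isomorphism. So
$$H^*(\Coind N)=\Hom(S(\hg^e_+),\Wh N).$$
This finishes the proof of (1). It also shows that every nonzero homogeneous class is sent to a nonzero element of $\Wh N$ by some monomial $w$, which is (3).
\end{proof}

\subsection{Exactness}
Let $\OCat_\chi$ be the category of $\Gamma$-graded $\hg$-modules $M$ of level $k$ with the following two properties. The degrees in $M$ are bounded above. The component of each degree is a Whittaker $\ug$-module with a finite dimensional space of Whittaker vectors. By (W1), this category is abelian and contains the modules of Proposition \ref{Prop:Verma}.

\begin{Prop}\label{Prop:exact}
For $M\in\OCat_\chi$ we have $H^i(M)=0$ for $i\neq0$. So $H^0$ is exact on $\OCat_\chi$. Moreover,
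$$\ch H^0(M)=\frac R{R_e}\ch\Wh M.$$
\end{Prop}
\begin{proof}
Fix a degree $p$. We prove both claims in degree $p$, by induction on the top degree of $M$. If the top degree is less than $p$, there is nothing to prove. Otherwise let $N$ be the component of top degree. We have natural maps
$$\Ind N\xrightarrow{\ \sigma\ }M\xrightarrow{\ \tau\ }\Coind N,$$
where the gradings are shifted appropriately. Their kernels and cokernels have smaller top degree, so the induction hypothesis applies to them.

Let $i>0$. In degree $p$, the group $H^i(\im\sigma)$ lies between $H^i(\Ind N)=0$ and $H^{i+1}(\ker\sigma)=0$ in an exact sequence, so it vanishes. Since $H^i(\operatorname{coker}\sigma)=0$, we get $H^i(M)=0$.

Let $i<0$. Then $H^i(\im\tau)$ lies between $H^{i-1}(\operatorname{coker}\tau)=0$ and $H^i(\Coind N)=0$. Since $H^i(\ker\tau)=0$, we again get $H^i(M)=0$.

Both sides of the character formula are now additive in exact sequences. It holds for $\Ind N$ by Proposition \ref{Prop:Verma}, since $\ch\Wh\Ind N=\dim\Wh N/R$ by (W1). It holds for $\ker\sigma$ and $\operatorname{coker}\sigma$ by induction. So it holds for $M$.
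\end{proof}

For a $\ug$-module $N$, let $\mathcal L(N)$ be the image of the Shapovalov map $\Ind N\to\Coind N$. If $N$ is irreducible, then $\mathcal L(N)$ is the irreducible quotient of $\Ind N$.

\begin{Thm}\label{Thm:simple}
For every finite dimensional irreducible $\uW$-module $V$ we have $H^0(\mathcal L(\Sk V))=L^k(V)$.
\end{Thm}
\begin{proof}
By Proposition \ref{Prop:exact}, this module is a quotient of $H^0(\Ind\Sk V)$ and a submodule of $H^0(\Coind\Sk V)$. Its component of weight $0$ is $V$, which is irreducible over $\Ca$ by Lemma \ref{Lem:iota}. By Proposition \ref{Prop:Verma}, every nonzero graded submodule contains $V$, and $V$ generates the module. So the module is irreducible with highest weight $V$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}
Let $X$ be the irreducible $\ug$-module generated by the highest vector of $L(\lambda)$. Then $L(\lambda)=\mathcal L(X)$ and $\Ann X=\J=\Ann\Sk V$. In particular, $\z$ acts on $X$ and on $\Sk V$ by the same character.

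Fix $\gamma\in\Gamma$. Set $E:=U(\hg_-)_\gamma$ and $E':=(U(\hg_+)_{-\gamma})^*$. These are finite dimensional $\lf$-modules. In weight $\gamma$, the Shapovalov map of a $\ug$-module $N$ is a map $E\otimes N\to E'\otimes N$. It is given by the matrix of the pairing
$$U(\hg_+)_{-\gamma}\otimes U(\hg_-)_\gamma\to U(\ug),$$
which multiplies and then projects to $U(\ug)$ along the PBW decomposition. After we specialize $\z$ to the above character, this matrix becomes an element $\varphi\in(\Hom(E,E')\otimes U(\lf))^L$. We have
$$L(\lambda)_\gamma=\im\varphi_X,\qquad\mathcal L(\Sk V)_\gamma=\im\varphi_{\Sk V}.$$
Apply Theorem \ref{Thm:rank} for every $\gamma$. We get
\begin{equation}\label{eq:first}
\sum_\gamma f_{L(\lambda)_\gamma}(\xi)e^\gamma=\frac{\ch\Wh\mathcal L(\Sk V)}{\dim V}f_X^{(m)}(\xi)+(\text{terms of degree}>m\text{ in }\xi).
\end{equation}

As an $\lf$-module, the Verma $\hg$-module $\Delta(\nu)$ is the tensor product of $U(\hg_-)$ and the Verma $\lf$-module $\Delta(\nu|_\tf)$. Hence
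$$\sum_\nu a_\nu e^{\langle\nu,\xi\rangle}e^{\gamma(\nu)}=\prod_\beta\left(1-e^{\langle\beta,\xi\rangle}e^{\bar\beta}\right)\sum_\gamma f_{L(\lambda)_\gamma}(\xi)e^\gamma,$$
where $\beta$ runs over the roots of $\hg_-$ with multiplicities, and $\bar\beta$ is the image of $\beta$ in $\Gamma$. At $\xi=0$ the product equals $R$. Taking the terms of degree $m$ in $\xi$ and using (\ref{eq:first}), we obtain
$$\frac1{m!}\sum_\nu a_\nu\langle\nu,\xi\rangle^me^{\gamma(\nu)}=\frac{R\cdot\ch\Wh\mathcal L(\Sk V)}{\dim V}f_X^{(m)}(\xi).$$
By Proposition \ref{Prop:exact} and Theorem \ref{Thm:simple},
$$R\cdot\ch\Wh\mathcal L(\Sk V)=R_e\ch L^k(V).$$
Finally, $m!f_X^{(m)}(\xi)=\sum_{\gamma(\nu)=0}a_\nu\langle\nu,\xi\rangle^m$, and this polynomial is nonzero by (O1). This proves (\ref{eq:main}). \qed

\section{Example of computation}\label{S_ex}
\subsection{A formula of Weyl type}
Let $\hat W_\lambda$ be the integral Weyl group of $\lambda$. Suppose that $\lambda$ is regular and
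\begin{equation}\label{eq:WKW}
\ch L(\lambda)=\sum_{y\in\hat W_\lambda}\operatorname{sgn}(y)\ch\Delta(y\lambda).
\end{equation}
This holds, for example, for the admissible modules of Kac and Wakimoto, see \cite{KT}. Let $\Sigma$ be the set of positive roots of $\lf$ that are integral on $\lambda$, and let $W_\Sigma$ be the group generated by their reflections.

\begin{Cor}\label{Cor:Weyl}
Under these assumptions,
$$\ch L^k(V)=\frac{\dim V}{|W_\Sigma|\,R_e}\sum_{y\in\hat W_\lambda}\operatorname{sgn}(y)\,e^{\gamma(y\lambda)}\prod_{\alpha\in\Sigma}\frac{\langle y\lambda,\alpha^\vee\rangle}{\langle\lambda,\alpha^\vee\rangle}.$$
\end{Cor}
\begin{proof}
The weights $y\lambda$ with $\gamma(y\lambda)=0$ are those with $y\in W_\Sigma$. So $f_X=\sum_{u\in W_\Sigma}\operatorname{sgn}(u)e^{u\lambda}$. This function vanishes at $0$ to order exactly $|\Sigma|$, and hence $m=|\Sigma|$ by (O1).

The polynomial $\sum_{u\in W_\Sigma}\operatorname{sgn}(u)\langle u\nu,\xi\rangle^m$ is antisymmetric and of degree $|\Sigma|$ in $\nu$. So it equals $\prod_{\alpha\in\Sigma}\langle\nu,\alpha^\vee\rangle$ times a function of $\xi$. It remains to group the terms of (\ref{eq:main}) into $W_\Sigma$-cosets, on which $\gamma$ is constant.
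\end{proof}

\subsection{The subregular orbit in $G_2$}
\begin{Ex}\label{Ex:G2}
Let $\g$ have type $G_2$, and let $e$ be subregular. Then $\ug=\g$, $m=1$, and the component group is $S_3$. The roots vanishing on $h$ form a pair of short roots, so $P_e=-\sum_{\alpha\text{ short}}\alpha^2$.

Let $\mu$ be a weight whose only integral positive root is a long root $\beta$, with $j:=\langle\mu,\beta^\vee\rangle>0$. Then $\ch L(\mu)=\ch\Delta(\mu)-\ch\Delta(\mu-j\beta)$. The ideal $\Ann L(\mu)$ corresponds to the subregular orbit, and $d=1$. Let $V$ be a corresponding $\Walg$-module. The right hand side in Proposition \ref{Prop:dim} is
$$-j^2\sum_{\alpha\text{ long}}\alpha^2=3j^2P_e.$$
So $n_V(\dim V)^2=3j^2$. Since $n_V$ divides $6$, we get $n_V=3$ and $\dim V=j$.

No short root is integral on $\mu$. Hence this central character does not occur in the parabolic category $\OCat$ defined by $h$, and $V$ cannot be reached by reducing modules from that category. Theorem \ref{Thm:main} applies nonetheless. Let $\lambda$ be the extension of $\mu$ to level $k$, and suppose that it is regular and satisfies (\ref{eq:WKW}). Write $e^{\gamma(y\lambda)}=q^{n(y)}$, where $q:=e^{(0,-1)}$. Since $\dim\g^e=4$, Corollary \ref{Cor:Weyl} gives
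$$\ch L^k(V)=\frac1{2\prod_{n\geqslant1}(1-q^n)^4}\sum_{y\in\hat W_\lambda}\operatorname{sgn}(y)\,\langle y\lambda,\beta^\vee\rangle\,q^{n(y)}.$$
\end{Ex}

\begin{thebibliography}{KRW}
\bibitem[A1]{A0} T. Arakawa, {\it Representation theory of superconformal algebras and the Kac--Roan--Wakimoto conjecture}. Duke Math. J. 130 (2005).
\bibitem[A2]{A1} T. Arakawa, {\it Representation theory of W-algebras}. Invent. Math. 169 (2007).
\bibitem[A3]{A2} T. Arakawa, {\it Representation theory of W-algebras, II}. Adv. Stud. Pure Math. 61 (2011).
\bibitem[AE]{AE} T. Arakawa, J. van Ekeren, {\it Rationality and fusion rules of exceptional W-algebras}. J. Eur. Math. Soc. 25 (2023).
\bibitem[BV]{BV} D. Barbasch, D. Vogan, {\it The local structure of characters}. J. Funct. Anal. 37 (1980).
\bibitem[BG]{BG} J. Bernstein, S. Gelfand, {\it Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}. Compositio Math. 41 (1980).
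\bibitem[BL1]{BL} R. Bezrukavnikov, I. Losev, {\it On dimension growth of modular irreducible representations of semisimple Lie algebras}. Progr. Math. 326 (2018).
\bibitem[BL2]{BL2} R. Bezrukavnikov, I. Losev, {\it Dimensions of modular irreducible representations of semisimple Lie algebras}. arXiv:2005.10030.
\bibitem[BBM]{BBM} W. Borho, J.-L. Brylinski, R. MacPherson, {\it Nilpotent orbits, primitive ideals, and characteristic classes}. Progr. Math. 78, Birkh\"auser, 1989.
\bibitem[BGK]{BGK} J. Brundan, S. Goodwin, A. Kleshchev, {\it Highest weight theory for finite W-algebras}. Int. Math. Res. Not. (2008).
\bibitem[BK]{BK} J. Brundan, A. Kleshchev, {\it Representations of shifted Yangians and finite W-algebras}. Mem. Amer. Math. Soc. 196 (2008).
\bibitem[DK]{DK} A. De Sole, V. Kac, {\it Finite vs affine W-algebras}. Jpn. J. Math. 1 (2006).
\bibitem[DR]{DR} G. Dhillon, S. Raskin, {\it Localization for affine W-algebras}. Adv. Math. 413 (2023).
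\bibitem[FKW]{FKW} E. Frenkel, V. Kac, M. Wakimoto, {\it Characters and fusion rules for W-algebras via quantized Drinfeld--Sokolov reduction}. Comm. Math. Phys. 147 (1992).
\bibitem[GG]{GG} W.L. Gan, V. Ginzburg, {\it Quantization of Slodowy slices}. Int. Math. Res. Not. (2002).
\bibitem[G]{Ginzburg} V. Ginzburg, {\it Harish-Chandra bimodules for quantized Slodowy slices}. Represent. Theory 13 (2009).
\bibitem[Ja]{Jantzen} J.C. Jantzen, {\it Einh\"ullende Algebren halbeinfacher Lie-Algebren}. Springer, 1983.
\bibitem[Jo]{Joseph} A. Joseph, {\it Goldie rank in the enveloping algebra of a semisimple Lie algebra, I, II}. J. Algebra 65 (1980).
\bibitem[KRW]{KRW} V. Kac, S.-S. Roan, M. Wakimoto, {\it Quantum reduction for affine superalgebras}. Comm. Math. Phys. 241 (2003).
\bibitem[KW1]{KW1} V. Kac, M. Wakimoto, {\it Quantum reduction and representation theory of superconformal algebras}. Adv. Math. 185 (2004).
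\bibitem[KW2]{KW2} V. Kac, M. Wakimoto, {\it On rationality of W-algebras}. Transform. Groups 13 (2008).
\bibitem[KT]{KT} M. Kashiwara, T. Tanisaki, {\it Characters of irreducible modules with non-critical highest weights over affine Lie algebras}. In: Representations and quantizations (Shanghai, 1998), 2000.
\bibitem[KM]{KM} O. Khomenko, V. Mazorchuk, {\it Structure of modules induced from simple modules with minimal annihilator}. Canad. J. Math. 56 (2004).
\bibitem[Li]{Li} H. Li, {\it Local systems of twisted vertex operators, vertex operator superalgebras and twisted modules}. Contemp. Math. 193 (1996).
\bibitem[L1]{HC} I. Losev, {\it Finite dimensional representations of W-algebras}. Duke Math. J. 159 (2011).
\bibitem[L2]{LOCat} I. Losev, {\it On the structure of the category $\mathcal O$ for W-algebras}. S\'emin. Congr. 24 (2012).
\bibitem[L3]{W_dim} I. Losev, {\it Dimensions of irreducible modules over W-algebras and Goldie ranks}. Invent. Math. 200 (2015).
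\bibitem[LO]{LO} I. Losev, V. Ostrik, {\it Classification of finite dimensional irreducible modules over W-algebras}. Compos. Math. 150 (2014).
\bibitem[LP]{LP} I. Losev, I. Panin, {\it Goldie ranks of primitive ideals and indexes of equivariant Azumaya algebras}. arXiv:1802.05651.
\bibitem[MS]{MS} V. Mazorchuk, C. Stroppel, {\it Categorification of (induced) cell modules and the rough structure of generalised Verma modules}. Adv. Math. 219 (2008).
\bibitem[MiS]{MiS} D. Mili\v{c}i\'c, W. Soergel, {\it The composition series of modules induced from Whittaker modules}. Comment. Math. Helv. 72 (1997).
\bibitem[P]{Premet} A. Premet, {\it Special transverse slices and their enveloping algebras}, with an appendix by S. Skryabin. Adv. Math. 170 (2002).
\end{thebibliography}
\end{document}
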